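\documentclass[a4paper]{amsart}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{bigcor}[bigthm]{Corollary}
\newtheorem*{dconj}{Doubling conjecture}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\setenumerate[1]{leftmargin=*,label=(\roman*)}

\newcommand{\double}{\mathsf{d}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cp}{\mathbb{CP}^2}
\newcommand{\bcp}{\overline{\mathbb{CP}}{}^2}
\newcommand{\rp}{\mathbb{RP}^2}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
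\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[The doubling conjecture in all dimensions]{The doubling conjecture for positive scalar curvature holds in every dimension except four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Rosenberg and Weinberger conjectured that a compact manifold carries a metric of positive scalar curvature with mean convex boundary whenever its double carries a metric of positive scalar curvature. We prove this for all compact manifolds of dimension at least five. We disprove it in dimension four, where we find spin counterexamples with boundary $S^3$ as well as simply connected counterexamples. In dimension four the conjecture does hold after taking connected sums with copies of $S^2\times S^2$. The positive results combine surgery with mean convex domains in a covering of the double. The counterexamples are detected by minimal hypersurfaces and Seiberg--Witten theory.
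\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Gromov and Lawson showed that a metric of positive scalar curvature (psc) with mean convex boundary on a compact manifold $M$ gives rise to a psc-metric on the double $\double M=M\cup_{\partial M}M^\op$, see \cite[Theorem 5.7]{GLspin} and \cite{BH}. A psc-metric on $\double M$ need not be related to the reflection in any way. Nevertheless, Rosenberg and Weinberger proposed that the implication can be reversed.

\begin{dconj}[{\cite[Conjecture 7.1]{RW}}]
Let $M$ be a compact manifold with boundary. There is a psc-metric on $\double M$ if and only if there is a psc-metric with mean convex boundary on $M$.
\end{dconj}

They verified this in dimensions at least $6$ under strong hypotheses on fundamental groups. The best result known to us is due to Frenck \cite[Theorems A and B]{Fre}. It covers oriented manifolds of dimension at least $5$ such that, for each boundary component $N$, the image of $\pi_1(N)\to\pi_1(M)$ is a retract of $\pi_1(M)$. It needs a further cohomological condition if $M$ is almost spin. If $\partial M$ is disconnected, it also needs $\dim M\le 11$ or additional restrictions on the boundary. Our first result removes all of these assumptions.

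\begin{bigthm}\label{main:high}
The doubling conjecture holds for every compact manifold of dimension at least $5$.
\end{bigthm}

Here $M$ need not be orientable. Equivalently, if a double of dimension at least $5$ admits a psc-metric, then it admits one that is invariant under the reflection.

\medskip

In dimension $4$, some candidates for counterexamples were ruled out in \cite[Theorem C]{Fre}. We show that the conjecture is nevertheless false there.

\begin{bigthm}\label{main:counter}
The following compact oriented $4$-manifolds admit no psc-metric with mean convex boundary, although their doubles admit psc-metrics.
\begin{enumerate}
\item For every $p\ge2$, a manifold $M_p$ with $\partial M_p=S^3$ and $\pi_1(M_p)\cong\bbZ/p$. It is spin if $p$ is odd.
\item A simply connected manifold with two boundary components.
\end{enumerate}
\end{bigthm}

The manifold $M_p$ is a punctured elliptic surface, obtained from the $K3$-surface by two logarithmic transformations of multiplicity $p$. The failure disappears after stabilization. The next theorem extends the stable result of \cite{Fre}, which concerns spherical boundaries and special fundamental groups, to all $4$-manifolds.

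\begin{bigthm}\label{main:stable}
Let $M$ be a compact connected $4$-manifold with non-empty boundary. Then $\double M\#k(S^2\times S^2)$ admits a psc-metric for some $k\ge 0$ if and only if $M\#l(S^2\times S^2)$ admits a psc-metric with mean convex boundary for some $l\ge0$.
\end{bigthm}

The conjecture is known in dimensions at most $2$, and for orientable $3$-manifolds it follows from work of Carlotto--Li \cite{CL}, see \cite[Appendix A]{Fre}. Appendix~\ref{sec:low} gives an argument which includes non-orientable $3$-manifolds. Altogether we obtain:

\begin{bigcor}\label{main:all}
The doubling conjecture holds for all compact manifolds of dimension $d$ if and only if $d\neq4$.
\end{bigcor}

\begin{remark}
For odd $p$, the manifold $M_p$ satisfies every hypothesis of \cite[Theorem A]{Fre} except the one on the dimension. We do not know whether there is a simply connected counterexample with connected boundary.
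\end{remark}

\noindent\textbf{Outline of the argument.}
The splitting condition in \cite{Fre} serves to extend the tangential $2$-type of a boundary component over $M$. We get around it by replacing $\double M$ with the covering $Y$ that belongs to the subgroup $\pi_1(M)$. This covering consists of $M$ and one piece $E_i$ for each boundary component $N_i$. The folding map sends $\pi_1(E_i)$ into the image of $\pi_1(N_i)$, whatever the groups are.

The pieces $E_i$ are in general non-compact. After a conformal change we cut them off along a strictly mean convex hypersurface. Only an inequality for the mean curvature is required, and such an inequality survives the smoothing of singularities. This is why no upper bound on the dimension appears. We obtain a compact manifold $P\supset M$ which has a psc-metric with mean convex boundary, and surgery leads from $P$ back to $M$.

For Theorem~\ref{main:counter}(i), suppose that $M_p$ has a psc-metric with mean convex boundary. In the universal covering we surround the $p$ boundary spheres by minimal hypersurfaces which are permuted by the deck group. Stretching necks along them and using an estimate of LeBrun, we find that $p$ divides $b^+$ of the universal covering. But this number is $4p-1$.

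Several ingredients are taken from earlier work. The idea of capping off a mean convex hypersurface with a reversed cobordism, and then cancelling by surgery, is due to Frenck \cite[Lemmas 3.1 and 3.4]{Fre}, who finds his hypersurfaces in finite cyclic coverings. Exhaustion by mean convex bubbles and their regularization are due to Gromov \cite{Gro}. For orientable manifolds of dimension at most $7$, Proposition~\ref{prop:domain} follows from a result of Chen \cite[Proposition 1.11]{Chen}, which builds on Wang--Zhu \cite{WZ}. Chen combines it with surgery to pass from complete psc-metrics on the interior of a manifold of dimension $5$, $6$ or $7$ to psc-metrics with minimal boundary. That paper also uses Seiberg--Witten theory on cylindrical ends to obstruct uniformly positive scalar curvature on open $4$-manifolds. The way we simplify fibre sums goes back to Mandelbaum \cite{Man} and Gompf \cite{GoSums}.

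\medskip

\noindent\textbf{Outline of the paper.}
Section~\ref{sec:prelim} collects the surgery and gluing results that we use. Section~\ref{sec:domains} constructs mean convex domains in coverings. In Section~\ref{sec:criterion} we prove a surgery criterion and deduce Theorems~\ref{main:high} and~\ref{main:stable}. Section~\ref{sec:counter} contains the proof of Theorem~\ref{main:counter}.

\section{Preliminaries}\label{sec:prelim}

Manifolds are smooth, $d$ denotes the dimension and $I=[0,1]$. The second fundamental form $\II$ and the mean curvature $H=\tr\II$ of a boundary refer to the outward normal $\nu$, with the sign for which Euclidean balls have $H>0$. \emph{Mean convex} means $H\ge0$.

We call a compact manifold \emph{mc-psc} if it admits a psc-metric with mean convex, possibly empty, boundary. Replacing such a metric $g$ by $e^{2\varepsilon f}g$, with $\partial_\nu f=1$ and $\varepsilon>0$ small, we may always assume that $H>0$.

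\subsection{Surgery and gluing principles}

\begin{theorem}[\cite{GLclass,SY}]\label{thm:GL}
A manifold obtained from an mc-psc manifold by a surgery of codimension at least $3$ in the interior is mc-psc.
\end{theorem}

\begin{theorem}[{\cite[Theorem 3.1]{LM}, in the form of \cite[Corollary 2.15]{Fre}}]\label{thm:LM}
A manifold obtained from a $d$-dimensional mc-psc manifold by attaching handles of index at most $d-2$ is mc-psc.
\end{theorem}

\begin{theorem}[{\cite[Theorem 3.7]{BH}}]\label{thm:BH}
Let $g$ be a psc-metric with mean convex boundary on a compact manifold, and let $g_0$ be the induced metric on the boundary. For every sufficiently large $C$, the metric $g$ can be changed in an arbitrarily small neighborhood of the boundary to a psc-metric of the form $dt^2+(1-Ct^2)g_0$ near the boundary.
\end{theorem}

Hence psc-metrics can be glued along isometric mean convex boundary components, after a change near the seam. In particular the double of an mc-psc manifold admits a psc-metric.

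\subsection{Surgery on null-homotopic circles}

The following fact is standard, compare \cite[Section 5.2]{GS}.

\begin{lemma}\label{lem:circles}
Let $M$ be a compact connected manifold of dimension $d\ge4$. Let $Z$ be the trace of the surgeries on $k$ disjoint null-homotopic framed circles in the interior of $M$. Assume that $w_2(Z)$ vanishes on $\pi_2(Z)$, or that $w_2(M)$ does not vanish on $\pi_2(M)$. Then the result of the surgeries is diffeomorphic, relative to $\partial M$, to $M\#k(S^2\times S^{d-2})$.
\end{lemma}

\begin{proof}
Since $d\ge4$, a generic homotopy of links is an isotopy. So we may assume that the circles form a trivial link in a ball. The result of the surgeries is then $M\#B_1\#\dots\#B_k$. Here $B_j$ is the normal sphere bundle of the $2$-sphere in $Z$ formed by the core of the $j$-th handle and a spanning disk. There are two vector bundles of rank $d-1$ over $S^2$, and $w_2$ distinguishes them. This settles the first case. In the second case, dragging a circle once across a sphere on which $w_2(M)$ is non-zero interchanges its two framings. So every $B_j$ can be made trivial.
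\end{proof}

\section{Mean convex domains in coverings}\label{sec:domains}

In this section we prove the following statement, which has no upper bound on the dimension.

\begin{prop}\label{prop:domain}
Let $Y$ be a connected covering of a closed manifold of dimension $d\ge3$ that admits a psc-metric. Then every compact subset of $Y$ lies in the interior of a compact codimension $0$ submanifold $P\subset Y$ which is mc-psc.
\end{prop}

We first explain how to smooth a singular mean convex boundary. The statement is essentially Gromov's regularization of bubbles \cite[Section 1.4, Step 2]{Gro}. We give a proof based on the convolution technique of Greene--Wu \cite{GW} and Wu \cite{Wu}.

\begin{lemma}\label{lem:smoothing}
Let $\Omega$ be a bounded open subset of a complete, connected, non-compact Riemannian manifold $Y$, and let $\delta>0$. Assume that, whenever $p\in\partial\Omega$ is a nearest boundary point to some point of $\Omega$, the set $\Omega$ is a smooth domain near $p$ with $H(p)\ge\delta$. Then every compact set $A\subset\Omega$ lies in the interior of a compact smooth domain $P\subset\Omega$ with strictly mean convex boundary.
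\end{lemma}

\begin{proof}
Let $\sigma=\dist(\,\cdot\,,\partial\Omega)$ on $\Omega$. Choose $a>0$ so small that $\sigma>3a$ on $A$, and that on $\overline\Omega$ the injectivity radius exceeds $4a$ and $4a|\Ric|\le\delta/2$. Put $O=\{a<\sigma<4a\}$. Constants $C$ below may depend on $a$, but not on the points of $O$ under consideration.

\smallskip
\emph{Step 1: support functions for $\sigma$.}
Let $y\in O$ and $t=\sigma(y)$. Let $\gamma\colon[0,t]\to\overline\Omega$ be a unit speed geodesic from $y$ to a nearest point $p\in\partial\Omega$. The ball $B(y,t)\subset\Omega$ touches $\partial\Omega$ at $p$, so $\II\le C$ at $p$. Since $\tr\II\ge\delta$, we get $|\II|\le C$ at $p$.

For $v\in T_yY$ let $V$ be the parallel field along $\gamma$ such that $V(0)$ is the component of $v$ orthogonal to $\dot\gamma(0)$. Choose curves $\gamma_v$ from $\exp_yv$ to $\partial\Omega$, depending smoothly on small $v$, such that $\gamma_0=\gamma$ and the variation field in direction $v$ has normal part $V$. Define $\sigma_y(\exp_yv)$ to be the length of $\gamma_v$. Then $\sigma_y$ is smooth near $y$, and $\sigma_y\ge\sigma$ with equality at $y$. The variation formulas for length give, at the point $y$, that $\nabla\sigma_y=-\dot\gamma(0)$ and
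\[
-\nabla^2\sigma_y(v,v)=\beta(v,v)\coloneqq\II(V(t),V(t))+\int_0^t\langle R(V,\dot\gamma)\dot\gamma,V\rangle .
\]
Thus $\dot\gamma(0)$ lies in the kernel of $\beta$, and $\tr\beta\ge\delta/2$. Moreover $|\beta|\le\lambda$ for a constant $\lambda>0$ independent of $y$.

\smallskip
\emph{Step 2: traces on hyperplanes.}
Put $f=e^{-\lambda\sigma}$ and $f_y=e^{-\lambda\sigma_y}$. Then $f_y\le f$ with equality at $y$, and $\nabla^2f_y=\lambda f\cdot(\beta+\lambda\,d\sigma_y^2)$ at $y$. Let $\Pi\subset T_yY$ be a hyperplane with unit normal $\cos\vartheta\,\dot\gamma(0)+\sin\vartheta\,e$, where $e\perp\dot\gamma(0)$ is a unit vector. Then
\[
\tr_\Pi(\beta+\lambda\,d\sigma_y^2)=\tr\beta+(\lambda-\beta(e,e))\sin^2\vartheta\ge\delta/2 .
\]
Hence there is $\eta>0$ such that, for all $y\in O$ and all hyperplanes $\Pi\subset T_yY$,
\begin{equation}\label{eq:support}
\tr_\Pi\nabla^2f_y(y)\ge\eta,\qquad |df_y(y)|+|\nabla^2f_y(y)|\le C .
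\end{equation}
The second inequality implies that $s\mapsto f(c(s))+Cs^2$ is convex for every curve $c$ in $O$ whose speed and acceleration are at most $2$.

\smallskip
\emph{Step 3: convolution.}
Let $\chi$ be a smooth radial probability density supported in the unit ball of $\bbR^d$, and set
\[
f^\tau(x)=\int_{T_xY}f(\exp_x\tau v)\,\chi(v)\,dv .
\]
For small $\tau>0$ this function is smooth near the compact set $L=\{2a\le\sigma\le3a\}$, and $f^\tau\to f$ uniformly on $L$ as $\tau\to0$.

Let $x\in L$ and let $e_1,\dots,e_{d-1}$ be an orthonormal basis of a hyperplane $\Pi\subset T_xY$. For $|v|\le1$ let $v_j(s)$ be the parallel transport of $v$ along $s\mapsto\exp_x(se_j)$, and put $c_{j,v}(s)=\exp(\tau v_j(s))$. Then
\[
f^\tau(\exp_x se_j)=\int f(c_{j,v}(s))\,\chi(v)\,dv .
\]
For fixed $v$, all the curves $c_{j,v}$ start at $y=\exp_x\tau v$. Their initial velocities are within $C\tau$ of an orthonormal system, and their accelerations are at most $C\tau$. By \eqref{eq:support},
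\[
\liminf_{s\to0}\sum_j\frac{f(c_{j,v}(s))+f(c_{j,v}(-s))-2f(y)}{s^2}\ge\sum_j(f_y\circ c_{j,v})''(0)\ge\eta-C\tau .
\]
The difference quotients are uniformly bounded below by the convexity noted in Step 2. So Fatou's lemma gives $\tr_\Pi\nabla^2f^\tau(x)\ge\eta-C\tau$, which is positive for small $\tau$.

For small $\tau$, Sard's theorem provides a regular value $b$ of $f^\tau$ with $f^\tau<b$ on $\{\sigma=3a\}$ and $f^\tau>b$ on $\{\sigma=2a\}$. Put $P=\{\sigma\ge3a\}\cup\{x\in L: f^\tau(x)\le b\}$. This is a compact smooth domain, and its boundary has mean curvature $\tr_{T\partial P}\nabla^2f^\tau/|\nabla f^\tau|>0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:domain}]
If $Y$ is compact, take $P=Y$. Otherwise let $g$ be the lift of a psc-metric. It is complete, has bounded geometry, and $\scal_g$ is bounded below by a positive constant. Let $A$ be a compact smooth domain that contains the given compact set in its interior.

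\smallskip
\emph{Step 1: a conformal change.}
Lift a partition of unity subordinate to finitely many evenly covered balls in the base. This gives a partition of unity $(\chi_j)$ on $Y$ with uniformly bounded derivatives. Choose $x_j\in\operatorname{supp}\chi_j$ and a base point $o$. The function $\rho=\sum_j\dist(o,x_j)\chi_j\ge0$ is smooth and proper, and it has bounded gradient and Hessian. For small $\varepsilon>0$ the complete metric $\hat g=e^{2\varepsilon\rho}g$ therefore satisfies
\[
e^{2\varepsilon\rho}\scal_{\hat g}=\scal_g-2(d-1)\varepsilon\Delta\rho-(d-1)(d-2)\varepsilon^2|\nabla\rho|^2>0 .
\]
Put $w=e^{(d-1)\varepsilon\rho}$. This function is proper and $|\nabla\log w|$ is bounded. Integrals below refer to $g$. The $\hat g$-perimeter of a set $\Omega$ is $\Per_w(\Omega)=\int_{\partial^*\Omega}w$.

\smallskip
\emph{Step 2: bubbles.}
Let $h$ be a smooth function that equals $-1$ outside a compact set. Consider the functional
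\[
\mathcal A(\Omega)=\Per_w(\Omega)-\int_\Omega hw
\]
on sets of locally finite perimeter with $\int_\Omega w<\infty$. Along a minimizing sequence, $\Per_w(\Omega)$ and $\int_\Omega w$ are bounded. By compactness, lower semicontinuity and Fatou's lemma there is a minimizer $\Omega$.

We use the standard regularity theory, see \cite{Giu,Sim}. We may take $\Omega$ to be open, with $\partial\Omega$ equal to the support of the perimeter measure. The boundary has generalized $g$-mean curvature $h-\partial_\nu\log w$, and its tangent cones are area-minimizing. If a ball in $\Omega$ touches $\partial\Omega$ at $p$, then the tangent cones at $p$ lie in a half-space. They are therefore hyperplanes, and $\Omega$ is a smooth domain near $p$. At such a point the $\hat g$-mean curvature equals $e^{-\varepsilon\rho}h$.

If $|h|\le\Lambda$, the monotonicity formula and the bound on $|\nabla\log w|$ give
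\begin{equation}\label{eq:density}
\Per_w(\Omega)\ge\int_{\partial^*\Omega\cap B(x,1)}w\ge c_0\,w(x)\qquad\text{for all }x\in\partial\Omega .
\end{equation}
The constant $c_0>0$ depends only on $g$, $w$ and $\Lambda$.

\smallskip
\emph{Step 3: the choice of $h$.}
Let $\xi$ be a smooth vector field with $|\xi|\le1$ that equals the outward unit normal on $\partial A$. Choose a compactly supported smooth function $h_0\ge0$ with $h_0w>\dv(w\xi)$ on $A$. Set $\Lambda=1+\max h_0$ and $C_0=1+\int h_0w$. Let $c_0$ be the constant in \eqref{eq:density} for this $\Lambda$. The set
\[
K=A\cup\operatorname{supp}h_0\cup\{c_0w\le C_0\}
\]
is compact. Choose a compactly supported smooth $\psi\colon Y\to[0,1]$ with $\psi=1$ on $K$, and choose $\delta_0\in(0,1]$ with $\delta_0\int\psi w\le1$. Define
\[
h=h_0+\delta_0\psi-(1-\psi).
\]
Then $|h|\le\Lambda$ and $\int\max(h,0)w\le C_0$, and $h=h_0+\delta_0$ on $K$.

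Let $\Omega$ be a minimizer for this $h$. From $\mathcal A(\Omega)\le\mathcal A(\emptyset)=0$ we get $\Per_w(\Omega)\le C_0$. So $\partial\Omega\subset K$ by \eqref{eq:density}. Every point of $\Omega$ at distance more than $1$ from $K$ is then the centre of a unit ball in $\Omega$. As $\Omega$ has finite volume, it is bounded.

The divergence theorem gives $\Per_w(A)=\int_A\dv(w\xi)$ and $\Per_w(\Omega\cap A)\ge\int_{\Omega\cap A}\dv(w\xi)$. Combining this with $\Per_w(\Omega\cup A)+\Per_w(\Omega\cap A)\le\Per_w(\Omega)+\Per_w(A)$, we obtain
\[
0\le\mathcal A(\Omega\cup A)-\mathcal A(\Omega)\le\int_{A\setminus\Omega}\bigl(\dv(w\xi)-hw\bigr).
\]
The integrand is negative. Hence $A\setminus\Omega$ is a null set, and $\Omega$ contains the interior of $A$.

Finally, $e^{-\varepsilon\rho}h$ has a positive lower bound on $K\supset\partial\Omega$. So Lemma~\ref{lem:smoothing} applies to $\Omega\subset(Y,\hat g)$. It yields the required domain $P$, with the psc-metric $\hat g|_P$.
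\end{proof}

\section{A criterion for the doubling conjecture and the proofs of Theorems~\ref{main:high} and~\ref{main:stable}}\label{sec:criterion}

In this section $M$ is a compact connected manifold of dimension $d\ge4$ with boundary components $N_1,\dots,N_n$, where $n\ge1$.

\begin{defn}\label{def:fold}
Let $P=M\cup W_1\cup\dots\cup W_n$ be a $d$-manifold, where the $W_i$ are pairwise disjoint connected codimension $0$ submanifolds and $W_i\cap M=N_i$ is a boundary component of $W_i$. We say that $P$ \emph{folds onto $M$} if there is a retraction $r\colon P\to M$ such that
\begin{enumerate}
\item $TP$ is stably isomorphic to $r^*TM$, and
\item for every $i$ and a base point in $N_i$, the group $r_*\pi_1(W_i)$ is contained in the image of $\pi_1(N_i)\to\pi_1(M)$.
\end{enumerate}
\end{defn}

The double itself rarely folds onto $M$, but one of its coverings always does.

\begin{lemma}\label{lem:cover}
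There is a connected covering $Y$ of $\double M$ which contains a copy of $M$ and folds onto it.
\end{lemma}

\begin{proof}
Let $\phi\colon\double M\to M$ be the map that is the identity on both halves. Since $\double M$ is the boundary of $M\times I$ with smoothed corners, $T(\double M)$ is stably isomorphic to $\phi^*TM$.

Let $q_i\colon D_i\to\double M$ be the connected covering that belongs to the image of $\pi_1(N_i)$ in $\pi_1(\double M)$. A bicollar of $N_i$ lifts to $D_i$, and the lift induces a surjection $\pi_1(N_i)\to\pi_1(D_i)$. Every loop in $D_i$ can thus be homotoped into the two-sided hypersurface $N_i$, so it has even intersection number with $N_i$. Hence $N_i$ separates $D_i$. Let $E_i$ be the closure of the side that contains the lifted collar of $N_i$ in $M^\op$.

Glue each $E_i$ to $M$ along $N_i$ and call the result $Y$. The inclusion of $M$ and the maps $q_i|_{E_i}$ define a local diffeomorphism $q\colon Y\to\double M$. The pullback of a metric on $\double M$ is complete, because $M$ is compact and $E_i$ is closed in $D_i$. So $q$ is a covering. The map $r=\phi\circ q$ is a retraction onto $M$ that satisfies (i). It satisfies (ii) because $r_*\pi_1(E_i)\subset\phi_*(q_i)_*\pi_1(D_i)$, and the latter group is the image of $\pi_1(N_i)$.
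\end{proof}

The following criterion takes the place of \cite[Lemmas 3.1 and 3.4]{Fre}.

\begin{lemma}\label{lem:criterion}
If a compact mc-psc manifold $P$ folds onto $M$, then $M\#k(S^2\times S^{d-2})$ is mc-psc for some $k\ge0$.
\end{lemma}

\begin{proof}
Write $W=W_1\amalg\dots\amalg W_n$. It is a cobordism from $\partial M$ to $S=\partial P$, where $S$ may be empty.

\smallskip
\emph{Step 1: the $1$-handles of $W$.}
Each $W_i$ is connected. So $W$ has a handle decomposition relative to $\partial M$ without $0$-handles, and we order the handles by index. Let $W^{(1)}$ be the union of the collar and the $1$-handles.

Both feet of a $1$-handle lie over the same component $N_i$. Joining them by a path in $N_i$ closes the core of the handle to a loop $c$. By Definition~\ref{def:fold}(ii), we can choose the path so that $r\circ c$ is null-homotopic. By (i), the loop $c$ then preserves orientation. Slide one foot along the path until it is next to the other foot, and do this for all $1$-handles. This exhibits $W^{(1)}$ as a boundary connected sum of $\partial M\times I$ with copies of $S^1\times D^{d-1}$. Their core circles $c_1,\dots,c_m$ are mapped by $r$ to null-homotopic loops.

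\smallskip
\emph{Step 2: a cobordism.}
Let $Z$ be obtained from $P\times I$ by attaching $2$-handles along the circles $c_j\times\{1\}$. The null-homotopies extend $r\circ\mathrm{pr}_P$ to a map $R\colon Z\to M$. The obstruction to extending the stable isomorphism from (i) over such a handle lies in $\pi_1(\mathrm O)=\bbZ/2$. Since $\pi_1(\mathrm{SO}(d-1))\to\pi_1(\mathrm O)$ is onto, we can choose the framings so that all obstructions vanish. Then $TZ$ is stably isomorphic to $R^*TM$.

Let $W'$ be the result of the corresponding surgeries on $W$. The boundary of $Z$ is the union of $M\times\{1\}$ and
\[
Q=(P\times\{0\})\cup(S\times I)\cup W'\cong P\cup_S(W')^\op ,
\]
and these two parts meet in $\partial M\times\{1\}$. We regard $Z$ as a cobordism relative to the boundary from $M=M\times\{1\}$ to $Q$. The map $R$ is a retraction onto $M$.

\smallskip
\emph{Step 3: $Q$ is mc-psc.}
The surgery on $c_j$ replaces a summand $S^1\times D^{d-1}$ of $W^{(1)}$ by $D^2\times S^{d-2}$. In other words, it replaces a $1$-handle by a $(d-2)$-handle. As $d\ge4$, the cobordism $W'$ is built on $\partial M$ from handles of index at least $2$. Turning it upside down, we see that $Q$ arises from $P$ by attaching handles of index at most $d-2$. So $Q$ is mc-psc by Theorem~\ref{thm:LM}.

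\smallskip
\emph{Step 4: from $Q$ back to $M$.}
The product of $I$ with the union of $M$ and the collar in $W$ is a trivial cobordism on $M$. We obtain $Z$ from it by attaching the products of the handles of $W$ with $I$, which have the same indices as before, and the $2$-handles of Step 2. The latter are attached inside $W^{(1)}\times\{1\}$, so we may attach them directly after the $1$-handles. The circle $c_j\times\{1\}$ runs once over the $j$-th $1$-handle and misses the others. These handles therefore cancel in pairs. Thus $Z$ has a handle decomposition relative to $M$ in which all indices are at least $2$. Order it by index, and let $M'$ be the level above the $2$-handles.

Read backwards, a handle of index $j\ge3$ is the trace of a surgery of codimension $j$. So $M'$ arises from $Q$ by interior surgeries of codimension at least $3$. It is mc-psc by Theorem~\ref{thm:GL}.

The attaching circles of the $2$-handles are null-homotopic in $Z$. They are null-homotopic in $M$ as well, because $R$ is a retraction. Since $w_2(Z)=R^*w_2(M)$, either $w_2(Z)$ vanishes on $\pi_2(Z)$ or $w_2(M)$ does not vanish on $\pi_2(M)$. Lemma~\ref{lem:circles} now gives $M'\cong M\#k(S^2\times S^{d-2})$.
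\end{proof}

\begin{proof}[Proof of Theorems~\ref{main:high} and~\ref{main:stable}]
In both theorems, the passage from a metric with mean convex boundary to a metric on the double is Theorem~\ref{thm:BH}. For the converse we may assume that $M$ is connected with non-empty boundary.

Suppose that $d\ge4$ and that $\double M$ admits a psc-metric. Let $Y=M\cup E_1\cup\dots\cup E_n$ be the covering from Lemma~\ref{lem:cover}. By Proposition~\ref{prop:domain}, there is a compact mc-psc domain $P\subset Y$ that contains $M$ in its interior. Passing to a component, we may assume that $P$ is connected. Every component of $W_i=P\cap E_i$ then meets the connected hypersurface $N_i$, so $W_i$ is connected. Restricting $r$, we see that $P$ folds onto $M$. By Lemma~\ref{lem:criterion}, the manifold $M\#k(S^2\times S^{d-2})$ is mc-psc for some $k$.

If $d\ge5$, we remove the extra summands by surgeries on the spheres $S^2\times\{\mathrm{pt}\}$. These have codimension $d-2\ge3$, so $M$ is mc-psc. This proves Theorem~\ref{main:high}.

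Let $d=4$ and suppose that $\double M\#k(S^2\times S^2)$ admits a psc-metric. Then so does $\double M\#2k(S^2\times S^2)$, which is the double of $M\#k(S^2\times S^2)$. Applying the argument above to the latter manifold proves Theorem~\ref{main:stable}.
\end{proof}

\section{Counterexamples in dimension four}\label{sec:counter}

For a compact oriented $4$-manifold $W$, let $b^+(W)$ be the maximal dimension of a subspace of $H_2(W;\bbR)$ on which the intersection form is positive definite. For a closed manifold $X$, we write $X^\circ$ for the complement of an open ball.

\subsection{An obstruction}

\begin{theorem}[{\cite[Theorem 3]{LeB}}]\label{thm:lebrun}
Let $X$ be a closed oriented $4$-manifold with $b^+(X)\ge2$, and let $\mathfrak s$ be a spin$^c$-structure with non-zero Seiberg--Witten invariant. Then every metric $g$ and every self-dual harmonic $2$-form $\omega$ satisfy
\[
\int_X\scal_g|\omega|\le4\sqrt2\,\pi\,c_1(\mathfrak s)\cdot[\omega].
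\]
\end{theorem}

Applying this to both $\omega$ and $-\omega$, we obtain
\begin{equation}\label{eq:lebrun}
\int_X\scal_g|\omega|\le0 .
\end{equation}
The hypothesis holds for symplectic manifolds with $b^+\ge2$, by Taubes \cite{Tau}.

\begin{prop}\label{prop:obstruction}
Let $X$ be a closed connected oriented $4$-manifold, and let $\widehat X\to X$ be a connected regular covering with finite deck group $G$. Assume that $b^+(\widehat X)\ge2$ and that $\widehat X$ has a non-zero Seiberg--Witten invariant. If $X^\circ$ is mc-psc, then $|G|$ divides $b^+(\widehat X)$.
\end{prop}

\begin{proof}
We may assume that $G$ is non-trivial. The preimage of $X^\circ$ is $\widehat M=\widehat X\setminus B$, where $B$ is the union of open balls $B_\gamma=\gamma B_1$ for $\gamma\in G$. It carries a $G$-invariant psc-metric $g$ with strictly mean convex boundary.

\smallskip
\emph{Step 1: disjoint minimal barriers.}
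Choose disjoint collars $C_\gamma=\gamma C_1$ of the spheres $\partial B_\gamma$ in $\widehat M$, foliated by strictly mean convex parallel hypersurfaces. Call a subset of $\widehat M$ \emph{admissible} if it contains $C_1$ and misses all other $C_\gamma$. Among the admissible sets of least perimeter in the interior of $\widehat M$, choose a set $\Omega$ of least volume. By strict mean convexity its frontier $\Sigma$ does not touch the collars. As the dimension is $4$, $\Sigma$ is a smooth, closed, two-sided, stable minimal hypersurface.

Let $\gamma\neq1$. Both $\Omega\setminus\gamma\Omega$ and $\gamma^{-1}(\gamma\Omega\setminus\Omega)$ are admissible, and
\[
\Per(\Omega\setminus\gamma\Omega)+\Per(\gamma\Omega\setminus\Omega)\le\Per(\Omega)+\Per(\gamma\Omega)=2\Per(\Omega).
\]
So $\Omega\setminus\gamma\Omega$ also has least perimeter. By the choice of $\Omega$, the sets $\Omega$ and $\gamma\Omega$ have disjoint interiors. By the strong maximum principle, a component of $\Sigma$ and a component of $\gamma\Sigma$ are disjoint or equal. Hence $S=\bigcup_\gamma\gamma\Sigma$ is an embedded, two-sided, stable minimal hypersurface.

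The compact manifolds $W_\gamma=\gamma\overline\Omega\cup B_\gamma$ are unions of components of $\widehat X$ cut open along $S$. They have disjoint interiors, and all of them are orientation-preservingly diffeomorphic to $W=W_1$. Therefore
\begin{equation}\label{eq:lower}
|G|\,b^+(W)\le b^+(\widehat X).
\end{equation}
We will show that equality holds.

\smallskip
\emph{Step 2: long necks.}
Let $g_S$ be the induced metric on $S$. Let $u>0$ be a first eigenfunction of the Jacobi operator on each component of $S$. As in \cite{SY}, stability and the Gauss equation give
\[
\scal_{g_S}-2\Delta u/u\ge\scal_g+|\II|^2>0 .
\]
The left-hand side is the scalar curvature of the metric $g_S+u^2dt^2$ on $S\times\bbR$. Its slices are totally geodesic and isometric to $(S,g_S)$.

For $\ell\ge1$, cut $\widehat M$ along $S$ and insert $S\times[-\ell,\ell]$ with this metric. Smooth the seams by Theorem~\ref{thm:BH}, in a way that does not depend on $\ell$. Then extend the metric over $B$, again independently of $\ell$. We obtain metrics $g_\ell$ on $\widehat X$ of uniformly bounded geometry. There are constants $c,C>0$, independent of $\ell$, with $\scal\ge c$ outside $B$ and $\scal\ge-C$ on $B$. By \eqref{eq:lebrun}, every self-dual harmonic form $\omega$ of $g_\ell$ satisfies
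\begin{equation}\label{eq:concentration}
\int_{\widehat X}|\omega|\le\Bigl(1+\frac Cc\Bigr)\int_B|\omega| .
\end{equation}

\smallskip
\emph{Step 3: the limit.}
Let $b=b^+(\widehat X)$. By \eqref{eq:concentration}, restriction to $B$ is injective on self-dual harmonic forms. So the space of these forms for $g_\ell$ has a basis $\omega_{1,\ell},\dots,\omega_{b,\ell}$ which is orthonormal in $L^2(B)$. By \eqref{eq:concentration} the basis elements are bounded in $L^1(\widehat X,g_\ell)$, uniformly in $\ell$. By elliptic estimates they are uniformly bounded in every $C^k$-norm.

Let $W_\gamma^\infty$ be $W_\gamma$ with half-infinite necks attached. Along a subsequence $\ell\to\infty$, the forms converge smoothly on compact subsets of $\coprod_\gamma W_\gamma^\infty$. The limits are closed and self-dual, and they lie in $L^1\cap L^\infty\subset L^2$. They are linearly independent, since they are orthonormal on $B$.

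On the ends of $W_\gamma^\infty$ the metric is conformal to the product metric $u^{-2}g_S+dt^2$. Self-duality and the $L^2$-norm of $2$-forms are conformally invariant. For a manifold with cylindrical ends, the space of $L^2$-harmonic forms is isomorphic to the image of compactly supported cohomology in cohomology \cite[Proposition 4.9]{APS}. So the closed self-dual $L^2$-forms on $W_\gamma^\infty$ form a space of dimension $b^+(W)$. Hence $b\le|G|\,b^+(W)$, and equality holds in \eqref{eq:lower}.
\end{proof}

\begin{remark}
Let $X$ be a closed symplectic $4$-manifold whose fundamental group has finite order $m\ge2$. The Euler characteristic and the signature are multiplicative in coverings, so the universal covering has $b^+=m(b^+(X)+1)-1$. Hence $X^\circ$ is never mc-psc.
\end{remark}

\subsection{Punctured elliptic surfaces}

We use the following facts, see \cite{GoNuclei} and \cite[Chapters 3, 7 and 8]{GS}. Let $K=E(2)$ be an elliptic $K3$-surface with a cusp fibre and a section. The fibre sum of $p$ copies of $K$ is the K\"ahler surface $E(2p)$. It is simply connected and spin, and $b^+(E(2p))=4p-1$.

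The \emph{nucleus} $\mathcal N\subset K$ is a regular neighborhood of the cusp fibre and the section. It consists of a $0$-handle and two $2$-handles, and it contains a tubular neighborhood $\nu F=T^2\times D^2$ of a regular fibre $F$. The complement of $\mathcal N$ is the Milnor fibre of $x^2+y^3+z^{11}$, which consists of a $0$-handle and twenty $2$-handles. Thus $K^\circ$ is obtained from $\mathcal N$ by attaching twenty $2$-handles. The manifold $U=\mathcal N\setminus\operatorname{int}\nu F$ is simply connected, because the section provides a disk in $U$ bounded by a meridian of $F$.

\medskip

Let $p\ge2$. Let a generator of $\bbZ/p$ act on $S^2\times T^2$ by a rotation of order $p$ on $S^2$ and a translation of order $p$ on $T^2$. The action is free and isometric, so the quotient $V$ admits a psc-metric. Choose $z\in S^2$ off the axis of rotation. The image $F'\subset V$ of $\{z\}\times T^2$ has an evenly covered neighborhood $\nu F'=T^2\times D^2$. Form the fibre sums along $F'$ and $F$,
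\[
X_p=V\#_FK,\qquad\mathcal N_p=V\#_F\mathcal N,
\]
and put $M_p=X_p^\circ$.

\begin{lemma}\label{lem:double-psc}
The double of $M_p$ admits a psc-metric.
\end{lemma}

\begin{proof}
The manifold $M_p$ arises from $\mathcal N_p$ by attaching twenty $2$-handles along circles in $\partial\mathcal N$. Hence $\double M_p=\partial(M_p\times I)$ arises from $\double\mathcal N_p=\partial(\mathcal N_p\times I)$ by surgery on twenty framed circles. We push these circles into $U\subset\double\mathcal N_p$. The trace of the resulting surgeries on $U$ is $(K^\circ\setminus\operatorname{int}\nu F)\times I$, which is spin. By Lemma~\ref{lem:circles},
\begin{equation}\label{eq:split}
\double M_p\cong\double\mathcal N_p\#20(S^2\times S^2).
\end{equation}

Next, $\double\mathcal N_p$ is the fibre sum of $V$, $\double\mathcal N$ and $V^\op$, along $F$ and its mirror image. A fibre sum is the outgoing end of a cobordism from the disjoint union of the summands. This cobordism is obtained by attaching $T^2\times D^2\times[-1,1]$ along the two tubular neighborhoods. The standard handle decomposition of $T^2$ divides it into one $1$-handle, two $2$-handles and one $3$-handle. The belt sphere of the $3$-handle is the meridian $\mu=\{\mathrm{pt}\}\times\partial D^2$, with its product framing.

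Consequently, surgery on $\mu$ and on its mirror image turns $\double\mathcal N_p$ into a manifold $X'$ which also arises from $V\amalg\double\mathcal N\amalg V^\op$ by two $0$-surgeries and four $1$-surgeries. Moreover, $\double\mathcal N=\partial(\mathcal N\times I)$ arises from $S^4$ by two $1$-surgeries. All these surgeries have codimension at least $3$. So $X'$ admits a psc-metric by Theorem~\ref{thm:GL}.

Push $\mu$ into the interior of $U$. Its framing is the one induced by the disk $\{\mathrm{pt}\}\times D^2$ in the spin manifold $K$. So the trace of the surgery on $\mu$ in $K$ is spin, and hence so is the trace in $U$. Applying Lemma~\ref{lem:circles} to $U$ and to its mirror image gives $X'\cong\double\mathcal N_p\#2(S^2\times S^2)$. By \eqref{eq:split} we have $\double M_p\cong X'\#18(S^2\times S^2)$, and this manifold admits a psc-metric.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:counter}(i)]
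The covering $S^2\times T^2\to V$ is trivial over $\nu F'$. It therefore induces a regular covering of $X_p$ with deck group $\bbZ/p$. The total space is the fibre sum of $S^2\times T^2$ with $p$ copies of $K$, which is $E(2p)$. Thus $\pi_1(M_p)\cong\bbZ/p$. For odd $p$ the transfer shows that $H^2(X_p;\bbZ/2)\to H^2(E(2p);\bbZ/2)$ is injective, so $X_p$ is spin.

The K\"ahler surface $E(2p)$ has a non-zero Seiberg--Witten invariant, and $p$ does not divide $b^+(E(2p))=4p-1$. By Proposition~\ref{prop:obstruction}, $M_p$ is not mc-psc. Its double admits a psc-metric by Lemma~\ref{lem:double-psc}.
\end{proof}

\subsection{A simply connected example}

We need two more published results.

The first is Kreck's stable classification \cite[Theorem C]{Kre}. Consider two closed oriented $4$-manifolds with fundamental group $\pi$ whose universal coverings are not spin. If they represent the same class in $\Omega_4^{\mathrm{SO}}(B\pi)$, they become diffeomorphic after connected sum with suitable numbers of copies of $S^2\times S^2$.

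The second is the vanishing theorem of Seiberg--Witten theory, see \cite[Section 3.11 and Proposition 36.1.3]{KM}. Suppose that a closed oriented $4$-manifold is divided into two parts with $b^+\ge1$ by a connected $3$-manifold which admits a psc-metric. Then the sum of its Seiberg--Witten invariants over all spin$^c$-structures is zero.

\begin{proof}[Proof of Theorem~\ref{main:counter}(ii)]
The intersection form of $K$ contains two orthogonal hyperbolic summands. So there are two orthogonal classes of square $2$. Represent them by connected surfaces, and make these disjoint by tubing. Blowing up one point on each surface gives disjoint surfaces $\Sigma_1,\Sigma_2\subset K\#2\bcp$ of square $1$. Let $M_0$ be the complement of open tubular neighborhoods of $\Sigma_1$ and $\Sigma_2$. The exceptional spheres provide disks in $M_0$ bounded by the meridians. So $M_0$ is simply connected, and it has two boundary components. Put $M=M_0\#k\bcp$, with $k$ to be chosen.

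The manifold $\double M_0$ has fundamental group $\bbZ$ and signature zero, and $\Omega^{\mathrm{SO}}_4(B\bbZ)\cong\bbZ$ is detected by the signature. By Kreck's theorem, $\double M_0\#\cp\#\bcp$ is stably diffeomorphic to $(S^1\times S^3)\#\cp\#\bcp$. Hence it admits a psc-metric after adding enough copies of $S^2\times S^2$. By Lemma~\ref{lem:circles}, adding such a copy has the same effect as adding $\cp\#\bcp$. Thus $\double M=\double M_0\#k(\cp\#\bcp)$ admits a psc-metric for large $k$.

Suppose that $M$ is mc-psc. Minimizing perimeter as in Step 1 of the proof of Proposition~\ref{prop:obstruction}, we find a two-sided stable minimal hypersurface which separates the two boundary components. Each of its components admits a psc-metric \cite{SY}. Each component also separates the simply connected manifold $X=K\#(k+2)\bcp\supset M$. A path from $\Sigma_1$ to $\Sigma_2$ in general position crosses some component an odd number of times. This component divides $X$ into two parts with $b^+\ge1$. So the Seiberg--Witten invariants of $X$ sum to zero. But the sum is $\pm1$ for $K$, and by the blow-up formula it is $\pm2^{k+2}$ for $X$. This is a contradiction.
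\end{proof}

\appendix

\section{Dimensions at most three}\label{sec:low}

In dimension $1$ there are no psc-metrics. In dimension $2$, let $M$ be connected with non-empty boundary. If $\double M$ admits a psc-metric, then $2\chi(M)=\chi(\double M)>0$, so $M$ is a disk and hence mc-psc.

In dimension $3$ we use Perelman's work \cite{MT}. A closed orientable $3$-manifold with a psc-metric is a connected sum of spherical space forms and copies of $S^1\times S^2$. So if $\double M$ admits a psc-metric, then $\pi_1(\double M)$ is virtually free, and so is its retract $\pi_1(M)$. The following proposition therefore completes the proof of Corollary~\ref{main:all}. For the classical results on $3$-manifolds used in its proof, see \cite{Hem}.

\begin{prop}
A compact connected $3$-manifold $M$ with virtually free fundamental group is mc-psc.
\end{prop}

\begin{proof}
By the loop theorem and the prime decomposition, $M$ is obtained by interior $0$-surgeries and by attaching $1$-handles from a disjoint union of irreducible manifolds with $\pi_1$-injective boundary components. Their fundamental groups embed in $\pi_1(M)$. By Theorems~\ref{thm:GL} and~\ref{thm:LM}, we may assume that $M$ is one of these manifolds and is not a ball. Its boundary components have virtually free fundamental groups and are not spheres. So they are projective planes.

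Cut $M$ along a maximal family of disjoint two-sided projective planes, no two of which are parallel and none of which is parallel to the boundary. Such a family is finite by Kneser--Haken finiteness. Let $Y$ be one of the resulting pieces. It is irreducible, its fundamental group embeds in $\pi_1(M)$, and all two-sided projective planes in it are parallel to the boundary. By the projective plane theorem \cite{Eps}, the boundary components generate $\pi_2(Y)$ as a $\pi_1(Y)$-module. Capping off the boundary spheres of the universal covering of $Y$ thus gives a $2$-connected manifold $\widehat Y$ without boundary.

If $\pi_1(Y)$ were infinite, $\widehat Y$ would be contractible. Its quotient by a free subgroup of finite index would be a closed aspherical $3$-manifold with free fundamental group, which is impossible. So $\pi_1(Y)$ is finite. If $Y$ is orientable, it is closed and hence a spherical space form. Otherwise $Y$ is homotopy equivalent to $\rp\times I$ by \cite{Eps}. It is then diffeomorphic to $\rp\times I$, by the Poincar\'e conjecture and \cite{Liv}.

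It follows that $M$ is a spherical space form, $\rp\times I$ or $\rp\times S^1$. Each of these is mc-psc.
\end{proof}

\end{document}
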